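\documentclass{article}

\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{simplification}[theorem]{Simplification}
\numberwithin{equation}{section}
\newenvironment{proof}{{\it Proof.}}{\hfill$\blacksquare$}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A universal width bound for orbits of compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
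We prove that every orbit of a compact linear group of cohomogeneity $c$ on the unit sphere has width $O(1/\sqrt{\log c})$, and that the orbit space has diameter at least $\pi/2-O(c^{-1/4})$. Both rates are optimal. This settles a conjecture of Dunbar, Greenwald, McGowan and Searle, and extends a theorem of Green from finite groups to all compact groups.

The width bound comes from an orthogonal decomposition of the whole space into large subspaces on which the orbit has small projections. For finite groups, this decomposition proves two conjectures of Sah, Sawhney and Zhao.
\end{abstract}

\section{Introduction}

We study the orbits of a closed subgroup $G\subset O(n)$, not necessarily connected, on the unit sphere $S^{n-1}$ of $V=\R^n$. The {\bf width} of the orbit of $x$ is
$$w(G,x):=\min_{y\in S^{n-1}}\max_{g\in G}|\la gx,y\ra|,$$
so that $Gx$ lies within distance $w(G,x)$ of a linear hyperplane. The {\bf diameter} $D(G)$ of $S^{n-1}/G$, for the angular distance, satisfies
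\begin{equation}\label{e-D}
\cos D(G)=\min_{x,y\in S^{n-1}}\max_{g\in G}\la gx,y\ra\leq \min_{x\in S^{n-1}} w(G,x).
\end{equation}
The {\bf cohomogeneity} $c(G)$ is the dimension of $V/G$.

A reducible action has $D(G)\geq\pi/2$. For an irreducible one, a large dimension does not force $D(G)$ to be close to $\pi/2$: the group $O(q)\times O(2)$, acting on $q\times 2$ matrices, has $D(G)=\pi/4$ for all $q\geq2$. Its cohomogeneity, however, is only $2$. The following conjecture, which we paraphrase from Dunbar, Greenwald, McGowan and Searle \cite{dgms}, says that the cohomogeneity is the relevant parameter.

\begin{conjecture}\label{conj-d}
For irreducible actions, $D(G)$ tends to $\pi/2$ as $c(G)\to\infty$, uniformly in $n$ and $G$.
\end{conjecture}

For finite groups, where $c(G)=n$, Green \cite{green} proved more: every orbit has width $O(1/\sqrt{\log n})$. Sah, Sawhney and Zhao \cite{ssz1,ssz2} proposed two stronger forms of his theorem. Here and below, $P_E$ is the orthogonal projection on $E$, and $C$ is a universal constant that may change from line to line.

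\begin{conjecture}\label{conj-s}
Let $G\subset O(n)$ be finite and $x\in S^{n-1}$.
\begin{enumerate}
\item For every $1\leq k\leq n$, some subspace $E$ of dimension $k$ satisfies $|P_Egx|\leq C/\sqrt{\log(2n/k)}$ for all $g\in G$.
\item The orbit $Gx$ lies in a cube of side $C/\sqrt{\log (2n)}$ centered at the origin.
\end{enumerate}
\end{conjecture}

We prove both conjectures. Our main statement involves one more invariant of the group.

\begin{definition}
We denote by $m(G)$ the largest rank of a simple factor of the identity component $G^0$. If there is no simple factor, for instance if $G$ is finite, we set $m(G)=1$.
\end{definition}

\begin{theorem}\label{t-main}
Let $G\subset O(n)$ be closed, $x\in S^{n-1}$ and $2\leq L\leq n/m(G)$. Then $\R^n$ is an orthogonal sum of subspaces $V_i$, each of dimension at least $n/L$, such that
$$|P_{V_i}gx|\leq \frac{C}{\sqrt{\log L}}\qquad\mbox{for all $i$ and all }g\in G.$$
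\end{theorem}

In terms of the cohomogeneity alone, we have the following.

\begin{theorem}\label{t-coh}
For every closed $G\subset O(n)$ of cohomogeneity $c$, and every $x\in S^{n-1}$,
$$w(G,x)\leq \frac{C}{\sqrt{\log (2c)}},\qquad\qquad D(G)\geq \frac\pi2-\frac{C}{c^{1/4}}.$$
Both rates are optimal, already for irreducible actions.
\end{theorem}

\begin{corollary}\label{c-conj}
Conjectures \ref{conj-d} and \ref{conj-s} hold.
\end{corollary}

A universal positive lower bound for the nonzero values of $D(G)$ was found by Gauthier and Rossi \cite{gr} for connected unitary groups, apart from spin representations, and by Gorodski, Lange, Lytchak and Mendes \cite{gllm} for all groups when $n\geq3$. A recent extension to irreducible symmetric spaces is in \cite{cdz}. These bounds do not improve as $c(G)$ grows. Diameters of polar actions were computed by McGowan and Searle \cite{ms}. To the best of our knowledge, Conjecture \ref{conj-d} was open for general infinite groups, the first part of Conjecture \ref{conj-s} was known only for $k\leq n/(\log n)^C$, see \cite{ssz2}, and the second part was open. The bound in the first part is optimal by \cite{ssz2}.

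Our starting point is the idea of \cite{gr}. There, the orbit of a suitable vector consists of decomposable tensors, hence has overlap at most $1/\sqrt2$ with $(v_1\otimes w_1+v_2\otimes w_2)/\sqrt2$, and the general case is reduced to a short list of basic representations. We replace the sum of two terms by a sum of $M$ terms, and choose $M$ according to the orbit. For the diameter we use, as in \cite{gr}, products of highest weight vectors.

Several other ingredients are borrowed. Choosing a good scale among logarithmically many, and isolating alternating groups in primitive groups, are ideas of Green \cite{green}. Random subspaces were brought to this problem in \cite{ssz2}. The analysis of normal subgroups is of a classical kind, see \cite{collins,gllm}, and relies on the classification of finite simple groups. What is new is the treatment of the Lie factors, and the use of one estimate, based on Hardy's inequality, that applies to whole subspaces in direct sums and in tensor products alike.

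\begin{remark}
In \cite[Section 5.1]{gr}, the time needed to steer a quantum system with drift of norm one is bounded below by the distance between orbits of the group generated by the controls. If the closure of this group has cohomogeneity $c$, Theorem \ref{t-coh} thus bounds the minimum time from below by $\pi/2-Cc^{-1/4}$.
\end{remark}

The article is organized as a chain of reductions. Section \ref{s-est} gives the estimates for direct sums and tensor products. Section \ref{s-red} reduces Theorem \ref{t-main} to a few representations of one large simple group, which are studied in Section \ref{s-study}. The main results are proved in Section \ref{s-proofs}. Appendix \ref{appendix} contains the group-theoretic lemmas.

\section{Estimates for the width}\label{s-est}

We write $a\lesssim b$ for $a\leq Cb$. Hermitian spaces are regarded as Euclidean spaces, with the real part of the scalar product.

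\subsection{Gaussian width}

For a subspace $E$, let $\xi_E$ be a standard Gaussian vector in $E$. For a bounded set $T$, define
$$\gamma_E(T):=\mathbb{E}\sup_{z\in T}|\la z,\xi_E\ra|.$$
We write $\gamma(T)$ when $E$ is the whole space, so that $\gamma_E(T)=\gamma(P_ET)$. We use four standard facts, see \cite[Chapters 5, 7, 8]{vershynin}. All sets in them lie in unit balls.
\begin{description}
\item[(G1)] $\gamma_E(T)\leq\sqrt{\dim E}$. If $E\perp E'$, then $\gamma_E(T)\leq\gamma_{E\oplus E'}(T)\leq\gamma_E(T)+\gamma_{E'}(T)$.
\item[(G2)] $\gamma(T_1\cup\dots\cup T_N)\leq\max_i\gamma(T_i)+C\sqrt{\log N}$. In particular, if $T\subset\R^d$ has a $C/\sqrt d$-net with $N$ points, then $\gamma(T)\lesssim1+\sqrt{\log N}$.
\item[(G3)] (Chevet's inequality.) $\gamma(\{z\otimes z':z\in T,\ z'\in T'\})\lesssim\gamma(T)+\gamma(T')$. The same holds for the complex tensor product, which is the image of the real one under a map of norm $\sqrt2$. An $a\times b$ Gaussian matrix over $\R$, $\C$ or $\mathbb{H}$ has expected operator norm $\lesssim\sqrt a+\sqrt b$.
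\item[(G4)] (\cite[Theorem 7.7.1]{vershynin}.) Let $T\subset\R^d$, and let $E$ be a uniformly random subspace of dimension $k$. With probability at least $1-2e^{-k}$, we have $\sup_{z\in T}|P_Ez|\lesssim(\gamma(T)+\sqrt k)/\sqrt d$.
\end{description}

\subsection{The choice of the scale}

To a vector $z$ we will attach a nonincreasing function $\sigma_z\geq0$ on $(0,\infty)$ with $\int\sigma_z^2=|z|^2$, called its {\bf profile}. Given the profile, set
$$\Phi_z(M):=M^{-1/4}\left(\int_0^M\sigma_z^{4/3}\right)^{3/4}.$$

\begin{lemma}\label{l-scale}
Let $z_1,\dots,z_r$ satisfy $\sum_\nu|z_\nu|^2\leq4$. For all $M_0>0$ and $R>1$, there exists $M\in[M_0,RM_0]$ such that $\Phi_{z_\nu}(M)^2\leq24/\log R$ for all $\nu$.
\end{lemma}
\begin{proof}
Hardy's inequality with exponent $3/2$ gives
$$\int_0^\infty\Phi_z(M)^2\,\frac{dM}M=\int_0^\infty\left(\frac1M\int_0^M\sigma_z^{4/3}\right)^{3/2}dM\leq3^{3/2}\int_0^\infty\sigma_z^2\leq6|z|^2.$$
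Sum over $\nu$, and observe that $[M_0,RM_0]$ has measure $\log R$ for $dM/M$.
\end{proof}

\subsection{Direct sums}

Consider an orthogonal sum $\bigoplus W_i$, with $d_i=\dim W_i$. The profile of $z=(z_i)$ is the nonincreasing rearrangement of a step function taking the value $|z_i|/\sqrt{d_i}$ on an interval of length $d_i$, for each $i$. It is preserved by the orthogonal maps that permute the $W_i$.

\begin{proposition}\label{p-sum}
If $E=\bigoplus_{i\in I}W_i$ has dimension at most $M$, then $\gamma_E(T)\lesssim\sqrt M\,\sup_{z\in T}\Phi_z(M)$.
\end{proposition}
\begin{proof}
For $\xi\in E$, H\"older's inequality gives
$$|\la z,\xi\ra|\leq\sum_{i\in I}d_i\,\frac{|z_i|}{\sqrt{d_i}}\,\frac{|\xi_i|}{\sqrt{d_i}}\leq M^{1/4}\Phi_z(M)\left(\sum_{i\in I}\frac{|\xi_i|^4}{d_i}\right)^{1/4}.$$
For Gaussian $\xi$ we have $\mathbb{E}|\xi_i|^4\leq3d_i^2$. The last sum then has expectation at most $3M$.
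\end{proof}

\subsection{Tensor products}

Consider a space of rectangular matrices over $\F\in\{\R,\C,\mathbb{H}\}$, with the Hilbert--Schmidt norm. The profile $\sigma_z(s)$ is the $\lceil s\rceil$-th singular value of $z$, or $0$ if there is none. It is preserved by left and right multiplication by unitary matrices.

The following is a version of \cite[Lemma A.1]{gr} with $M$ terms. A Gaussian block with $M$ rows plays the role of $\sum_{i\leq M}v_i\otimes w_i$, and $z$ need not be decomposable.

\begin{proposition}\label{p-tens}
Let $E$ consist of the matrices supported on $a$ given rows and $b$ given columns. If $\min(a,b)\leq M\leq8\min(a,b)$, then $\gamma_E(T)\lesssim\sqrt{ab}\,\sup_{z\in T}\Phi_z(M)$.
\end{proposition}
\begin{proof}
A matrix $\xi\in E$ has rank at most $M$. By von Neumann's trace inequality and H\"older's inequality,
$$|\la z,\xi\ra|\leq\|\xi\|_{op}\int_0^M\sigma_z\leq\|\xi\|_{op}\sqrt M\,\Phi_z(M).$$
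By (G3), $\mathbb{E}\|\xi_E\|_{op}\lesssim\sqrt{\max(a,b)}$.
\end{proof}

\section{Reduction to basic representations of large simple groups}\label{s-red}

In this section and the next one, $G$, $x$ and $L$ are as in Theorem \ref{t-main}, and $m=m(G)$. Thus $n\geq Lm\geq L$. We assume that $L$ exceeds a large universal constant, since otherwise the decomposition with a single term will do.

\begin{definition}
A subspace $E\subset V$ is {\bf flat} if
$$\dim E\geq \frac n{\sqrt L}\qquad\mbox{and}\qquad\gamma_E(Gx)\lesssim\sqrt{\frac{\dim E}{\log L}}.$$
A {\bf packing} of a subspace $W$ is a family of mutually orthogonal flat subspaces of $W$. Its {\bf defect} is the codimension of their sum in $W$.
\end{definition}

\begin{simplification}\label{s-1}
It is enough to find a packing of $V$ with defect $\lesssim nL^{-1/40}$.
\end{simplification}
\begin{proof}
Let $(E_j)$ be such a packing. The orthogonal complement of its sum has dimension $\rho\leq n/2$. Split this complement orthogonally into subspaces $R_j$ with $\dim R_j\leq\lceil2\rho\dim E_j/n\rceil$. Since $\dim E_j\geq\sqrt L$, we have $\dim R_j\lesssim L^{-1/40}\dim E_j$. By (G1), the spaces $F_j=E_j\oplus R_j$ are flat, and their sum is $V$.

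Set $k=\lceil nL^{-3/4}\rceil$, so that $L^{1/4}\leq k\lesssim L^{-1/4}\dim F_j$. Split each $F_j$ orthogonally into pieces with dimensions in $[k,2k)$, and apply to them a uniformly random element of $O(F_j)$. There are at most $L$ pieces in all, and $2Le^{-k}<1$. By (G4), with positive probability every piece $V_i\subset F_j$ satisfies
$$\max_{g\in G}|P_{V_i}gx|\lesssim\frac{\gamma_{F_j}(Gx)+\sqrt{2k}}{\sqrt{\dim F_j}}\lesssim\frac1{\sqrt{\log L}}+L^{-1/8}.$$
This is the conclusion of Theorem \ref{t-main}.
\end{proof}

\medskip

Among the orthogonal decompositions $V=\bigoplus W_i$ into nonzero subspaces permuted by $G$, fix one with the largest number of terms. We call the $W_i$ the {\bf blocks}. For a block $W$, let $G_W$ be its stabilizer and $H$ the image of $G_W$ in $O(W)$. Then $m(H)\leq m$, and
\begin{equation}\label{e-iso}
W\mbox{ is isotypic under every closed normal subgroup of }H.
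\end{equation}
Indeed, $H$ permutes the isotypic components. If there were several, their images under $G$ would refine the decomposition.

\begin{simplification}\label{s-2}
It is enough to find a packing with defect $\lesssim dL^{-1/20}$ of each block $W$ of dimension $d>nL^{-1/10}$.
\end{simplification}
\begin{proof}
We pack the sum of the other blocks. All the points of $Gx$ have the same profile with respect to $\bigoplus W_i$. By Lemma \ref{l-scale}, there exists $M\in[nL^{-1/20},nL^{-1/40}]$ with $\Phi_x(M)^2\lesssim1/\log L$. The blocks of dimension at most $nL^{-1/10}$ have dimension at most $M/2$. We can thus gather them into sums with dimensions in $(M/2,M]$, leaving out a total dimension of at most $M/2$. These sums are flat by Proposition \ref{p-sum}. Together with the packings of the large blocks, they satisfy Simplification \ref{s-1}.
\end{proof}

\medskip

From now on, $W$ is a block of dimension $d>nL^{-1/10}$. In particular,
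\begin{equation}\label{e-d}
d\geq L^{9/10}m.
\end{equation}
Write $G$ as a disjoint union of cosets $G_Wg_a$. There are at most $L^{1/10}$ of them, since the blocks $g_a^{-1}W$ are distinct. For the same reason, the vectors $x_a=P_Wg_ax$ satisfy
\begin{equation}\label{e-xa}
P_WGx=\bigcup_aHx_a,\qquad\sum_a|x_a|^2\leq1.
\end{equation}

The next proposition describes $H$. It is proved in Appendix \ref{appendix}. We write $\Alt(q)$ for the alternating group and $W_\C$ for the complexification of $W$.

\begin{proposition}\label{p-struct}
Let $H\subset O(W)$ be closed and satisfy \eqref{e-iso}, and let $d=\dim W$. There exist mutually commuting closed subgroups $Z,S_1,\dots,S_t$ of $H$ with the following properties.
\begin{enumerate}
\item $Z$ is a normal subgroup, cyclic or a circle. It acts on $W_\C$ through a faithful character and its conjugate.
\item Each $S_j$ is a compact connected simple Lie group, or a perfect central extension of some $\Alt(q)$ with $q\geq5$. The group $H$ permutes the $S_j$ by conjugation.
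\item As an $S_j$-module, $W_\C$ is a sum of copies of a faithful irreducible module $U_j$ and of its conjugate. The dimensions $u_j=\dim U_j$ satisfy $u_j\geq2$ and $u_1\cdots u_t\leq d$.
\item The subgroup $N=ZS_1\cdots S_t$ has index at most $\exp(C\log^4(2d))$ in $H$.
\end{enumerate}
\end{proposition}

We use the terms \emph{natural}, \emph{standard} and \emph{quadratic} representation as in Lemma \ref{l-small}. We can now state our last reduction.

\begin{simplification}\label{s-3}
There is a subgroup $S\subset O(W)$ such that $W_\C$ is a sum of copies of an irreducible $S$-module $U$ and of its conjugate, and one of the following holds:
\begin{itemize}
\item $S=\Alt(q)$ with $q\geq L^{4/5}$, and $U$ is the natural representation;
\item $S$ is a classical simple Lie group of rank $l$, with $L^{2/5}\lesssim l\leq m$, and $U$ is standard or quadratic.
\end{itemize}
Moreover, if $S'$ is the centralizer of $S$ in $O(W)$, then $P_WGx$ is contained in the union of the $SS'$-orbits of finitely many vectors $z_\nu\in W$ with $\sum_\nu|z_\nu|^2\leq4$.
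\end{simplification}
\begin{proof}
Apply Proposition \ref{p-struct}, and note that $t\leq\log_2d$. The size of $S_j$ will mean $\dim S_j$ in the Lie case and $q$ in the alternating case.

Assume first that all sizes are at most $d^{9/10}$. Each of $Z,S_1,\dots,S_t$ has a $1/d$-net for the operator norm with at most $\exp(Cd^{9/10}\log d)$ points. For Lie factors this is Lemma \ref{l-net}, and for finite factors we take the whole group. Multiplying these nets gives a $(t+1)/d$-net of $N$. By \eqref{e-xa}, the set $P_WGx$ is a union of at most $L^{1/10}[H:N]$ orbits of $N$. Hence (G2) and \eqref{e-d} give
$$\gamma_W(Gx)\lesssim d^{9/20}\log d+\log^2d+\sqrt{\log L}\lesssim\sqrt{d/\log L}.$$
Then $W$ itself is flat, and there is nothing more to do.

Otherwise, some $S=S_j$ has size larger than $d^{9/10}$. Set $U=U_j$. In the alternating case we have $\dim U\leq d<q^{10/9}$. In the Lie case the rank satisfies $l\gtrsim d^{9/20}$, so $\dim U\lesssim l^{20/9}$. Lemma \ref{l-small} and \eqref{e-d} give the two stated possibilities.

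In both cases $\dim U\gtrsim d^{9/20}$. Since $u_1\cdots u_t\leq d$, the group $S$ has at most two conjugates in $H$. It also has at most two classes of automorphisms modulo inner ones. The elements of $H$ that normalize $S$ and act on it by inner automorphisms thus form a subgroup of index at most $4$. This subgroup lies in $SS'$. Splitting each orbit $Hx_a$ in \eqref{e-xa} into at most four of its orbits gives the $z_\nu$.
\end{proof}

\section{Study of alternating and classical groups}\label{s-study}

We now work under Simplification \ref{s-3}, and construct a packing of $W$ with defect $\lesssim dL^{-1/20}$. In each case we define a profile that is invariant under $SS'$. Given an interval whose endpoints have ratio $L^{1/20}$, Lemma \ref{l-scale} then provides a point $M$ in it such that
\begin{equation}\label{e-good}
\Phi_z(M)^2\lesssim1/\log L\qquad\mbox{for all }z\in P_WGx.
\end{equation}

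\subsection{The study of $\Alt(q)$}\label{s-alt}

The natural representation is of real type. Hence $W$ is the space of sequences $(y_1,\dots,y_q)\in B^q$ with $\sum y_i=0$, where $B$ is a Euclidean space of dimension $b=d/(q-1)$. The group $S$ permutes the entries, and $S'=O(B)$ acts diagonally. We use the profile of the direct sum $B^q$.

Choose $M\in[qbL^{-1/10},qbL^{-1/20}]$ satisfying \eqref{e-good}, and set $a=\lfloor M/b\rfloor\geq L^{1/2}$. Take $\lfloor q/a\rfloor$ disjoint sets $I\subset\{1,\dots,q\}$ with $a$ elements each, and let $E_I=W\cap B^I$. Then
$$\dim E_I=(a-1)b\geq M/2\geq n/\sqrt L.$$
By (G1) and Proposition \ref{p-sum} applied to $B^I$, each $E_I$ is flat. The defect is at most $ab+qb/a\lesssim dL^{-1/20}$.

\subsection{The study of standard representations}\label{s-std}

Here $W$ is the space of $q\times q'$ matrices over $\F=\R,\C$ or $\mathbb{H}$. The group $S=SO(q)$, $SU(q)$ or $Sp(q)$ acts on the left, and $S'$ is the unitary group of $\F^{q'}$ acting on the right. We use the profile given by the singular values.

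We have $l\leq q\leq3m$. By \eqref{e-d}, it follows that $q'\geq d/(12m)\geq L^{9/10}/12$. Thus $\rho:=\min(q,q')\geq L^{1/3}$.

Choose $M\in[\rho L^{-1/10},\rho L^{-1/20}]$ satisfying \eqref{e-good}, and set $p=\lceil\rho/M\rceil\leq2L^{1/10}$. Take $p$ disjoint sets of $a=\lfloor q/p\rfloor$ rows, and $p$ disjoint sets of $b=\lfloor q'/p\rfloor$ columns. Then $M/4\leq\min(a,b)\leq M$. The $p^2$ corresponding subspaces have dimension at least $d/(4p^2)\geq n/\sqrt L$, and they are flat by Proposition \ref{p-tens}. The defect is at most $2dp/\rho\lesssim dL^{-1/5}$.

\subsection{The study of quadratic representations}\label{s-quad}

Let $Q$ be the standard complex representation. After replacing $U$ by its conjugate if necessary, we have $U\subset Q\otimes Q'$ with $Q'=Q$ or $Q'=\bar Q$. Write the $U$-isotypic part of $W_\C$ as $U\otimes B$, and let $b=\dim_\C B$. Then $bl^2\lesssim d\lesssim bl^2$.

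The projection on $U\otimes B$, multiplied by $1$ or $\sqrt2$, embeds $W$ isometrically in the matrix space $Q\otimes(Q'\otimes B)$. This embedding commutes with $S$ and with $S'$, and $S'$ acts on $B$ only. The singular values thus define a profile that is invariant under $SS'$.

The weights of $Q$ are $\varepsilon_1,\dots,\varepsilon_{l+1}$ in the unitary case. In the other cases they are $\pm\varepsilon_1,\dots,\pm\varepsilon_l$, and possibly $0$. Choose $M\in[lL^{-1/10},lL^{-1/20}]$ satisfying \eqref{e-good}, and set
$$p=\lceil2l/M\rceil,\qquad a=\lfloor l/p\rfloor.$$
Then $L^{1/20}\leq p\leq3L^{1/10}$ and $M/8\leq a\leq M/2$. Take disjoint sets $I_1,\dots,I_p\subset\{1,\dots,l\}$ with $a$ elements each. Let $Q_i\subset Q$ and $Q_i'\subset Q'$ be the sums of the weight spaces with weights $\pm\varepsilon_\mu$, $\mu\in I_i$. They all have the same dimension, equal to $a$ or $2a$.

For $i<j$, consider the sum of the weight spaces of $W_\C$ with weights
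$$\pm\varepsilon_\mu\pm\varepsilon_{\mu'},\qquad\mu\in I_i,\ \mu'\in I_j.$$
This sum is stable under complex conjugation, so it is the complexification of a subspace $E_{ij}\subset W$. Different pairs $i<j$ involve different weights, so the $E_{ij}$ are mutually orthogonal. Each pair $(\mu,\mu')$ gives at least one weight of $U$, whence
$$\dim E_{ij}\geq a^2b\gtrsim d/p^2\gtrsim nL^{-3/10}.$$
The image of $E_{ij}$ lies in the sum of the two rectangular blocks $Q_i\otimes(Q_j'\otimes B)$ and $Q_j\otimes(Q_i'\otimes B)$. By (G1) and Proposition \ref{p-tens}, we get $\gamma_{E_{ij}}(Gx)\lesssim\sqrt{a^2b/\log L}$. Hence $E_{ij}$ is flat.

It remains to bound the defect. A product of weight vectors in $Q\otimes Q'$ is left out only if both factors come from the same $I_i$, or if one of them comes from none of the $I_i$. There are $\lesssim l^2/p+pl$ such products. The defect is then $\lesssim d(1/p+p/l)\lesssim dL^{-1/20}$.

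\section{Proof of main results}\label{s-proofs}

\subsection{Proof of Theorem \ref{t-main}}

By Simplifications \ref{s-1} and \ref{s-2}, we only need to pack each large block $W$ with defect $\lesssim dL^{-1/20}$. We have the following cases.
\begin{description}
\item[1] All the groups $S_j$ have size at most $d^{9/10}$. Then $W$ is flat, by the proof of Simplification \ref{s-3}.
\item[2] Some $S_j$ is a large alternating group. Apply Section \ref{s-alt}.
\item[3] Some $S_j$ is a large classical group. Apply Section \ref{s-std} or Section \ref{s-quad}.
\end{description}
No other case occurs, by Simplification \ref{s-3}.\hfill$\blacksquare$

\subsection{Rank and cohomogeneity}

To pass from Theorem \ref{t-main} to Theorem \ref{t-coh}, we compare $c(G)$ with $n/m(G)$.

\begin{proposition}\label{p-coh}
Let $V=V_1\oplus\dots\oplus V_s$ be an orthogonal decomposition into irreducible $G$-modules. Let $m_i$ be the invariant $m$ of the image of $G$ in $O(V_i)$, and set $r=\sum_i\dim V_i/m_i$. Then $c(G)\lesssim r^2$.
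\end{proposition}
\begin{proof}
A nontrivial representation of a simple Lie group has dimension larger than the rank. In particular, $r\geq1$. Fix a large universal constant $\Lambda$, and call a simple factor of $G^0$ large if its rank exceeds $\Lambda r$. Let $V_0$ be the sum of the $V_i$ with $m_i\leq\Lambda r$. Then $\dim V_0\leq\Lambda r^2$, and large factors act trivially on $V_0$.

Now let $m_i>\Lambda r$, and let $Y$ be an irreducible $G^0$-submodule of $(V_i)_\C$. By Clifford's theorem, all such $Y$ are equivalent up to the action of $G$ and complex conjugation. Hence some simple factor $S$ of rank $m_i$ acts nontrivially on $Y$. The module $Y$ is a tensor product over the simple factors, and $\dim Y\leq rm_i$. Thus no other large factor acts nontrivially on $Y$. Moreover, the tensor factor belonging to $S$ has dimension less than $m_i^2/\Lambda$, so it is standard by Lemma \ref{l-small}.

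It follows that $V=V_0\oplus\bigoplus_SV_S$, where $S$ runs over the large factors. Here $V_S$ is a sum of $t_S$ copies of the standard module $\F^q$ of $S$, on which the other large factors act trivially, and $\sum_St_S\leq r$. Since $t_S<q$, the orbits of $S$ in $V_S$ are the level sets of the Gram matrix. The product of the large factors then has cohomogeneity at most $\dim V_0+\sum_S4t_S^2\lesssim r^2$. The cohomogeneity of $G$ is not larger.
\end{proof}

\subsection{The orbit of a highest weight vector}

For the diameter, we are free to choose the orbit. We first consider a single simple group.

\begin{lemma}\label{l-hw}
Let $S$ be a compact connected simple Lie group of rank at most $m$, or a perfect central extension of $\Alt(q)$. Let $U$ be a faithful irreducible complex $S$-module of dimension $u$. Then some unit vector $v\in U$ satisfies $\gamma(Sv)\lesssim\sqrt m+u^{1/4}$.
\end{lemma}
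\begin{proof}
Consider first the alternating case. If $q$ is bounded or $u\gtrsim q^3$, then $\log|S|\lesssim u^{1/2}$, and any $v$ works by (G2). Otherwise, Lemma \ref{l-small} gives a vector $v$ fixed by $\Alt(q-2)$. Its orbit has at most $q^2$ points, so $\gamma(Sv)\lesssim\sqrt{\log q}\lesssim u^{1/4}$.

In the Lie case, let $l$ be the rank, $\lambda$ the highest weight and $v$ a unit highest weight vector. By Lemma \ref{l-net} and (G2),
\begin{equation}\label{e-orb}
\gamma(Sv)\lesssim\sqrt{\dim(Sv)\log u}.
\end{equation}
This is enough when $l$ is bounded, so let $l$ be large. If $U$ is standard, then $\gamma(Sv)\lesssim\sqrt l$ by (G1). If $U$ is quadratic, every point of $Sv$ is a sum of at most two decomposable tensors of norm at most one, and $\gamma(Sv)\lesssim\sqrt l$ by (G3).

In the remaining cases $u\gtrsim l^3$, by Lemma \ref{l-small}. By \eqref{e-orb}, it is enough to show that $\dim(Sv)\lesssim u^{2/5}$. Write $\lambda$ in the coordinates $\varepsilon_i$, and let $j$ be the number of coordinates that differ from the most frequent value. Recall that $u$ is at least the cardinality of the Weyl orbit of $\lambda$.
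\begin{itemize}
\item If $j\geq5$, permuting the coordinates gives $u\geq\binom l5$. Then $\dim(Sv)\lesssim l^2\lesssim u^{2/5}$.
\item If $j\leq4$, the group is orthogonal or symplectic, and the most frequent value is not zero, then sign changes give $u\geq2^{l-5}$. We conclude in the same way.
\item Otherwise, all but $Cl$ roots are orthogonal to $\lambda$. Then $\dim(Sv)\lesssim l\lesssim u^{1/3}$.
\end{itemize}
\end{proof}

\begin{proposition}\label{p-thin}
For every closed $G\subset O(n)$, some $x\in S^{n-1}$ satisfies
$$w(G,x)\lesssim\sqrt{m(G)/n}+n^{-1/4}.$$
\end{proposition}
\begin{proof}
Take any block $W$ and apply Proposition \ref{p-struct}. An irreducible $N$-submodule of $W_\C$ has the form $U_1\otimes\dots\otimes U_t$, after replacing some $U_j$ by their conjugates, and $Z$ acts on it by scalars. Let $X=v_1\otimes\dots\otimes v_t$, with $v_j$ given by Lemma \ref{l-hw}. The orbit $NX$ consists of decomposable tensors. We claim that
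\begin{equation}\label{e-NX}
\gamma(NX)\lesssim\sqrt{m(G)}+n^{1/4}.
\end{equation}

Assume first that all $u_j\leq\sqrt n$. Merge two tensor factors whenever the product of their dimensions is at most $\sqrt n$. At the end at most three factors remain, since $u_1\cdots u_t\leq n$, and each has dimension at most $\sqrt n$. Then (G3) and (G1) give $\gamma(NX)\lesssim n^{1/4}$. If instead $u_1>\sqrt n$, say, the product of the other factors has dimension less than $\sqrt n$. Then (G3) gives $\gamma(NX)\lesssim\gamma(S_1v_1)+n^{1/4}$. This proves \eqref{e-NX}.

Multiplying $X$ by $i$ if necessary, we may assume that its real part has norm at least $1/\sqrt2$. Let $x\in W$ be this real part, normalized. By (G1), $\gamma(Nx)\leq\sqrt2\,\gamma(NX)$. The orbit $Gx$ is a union of at most $n[H:N]$ images of $Nx$ under orthogonal maps. By (G2),
$$\gamma(Gx)\leq\gamma(Nx)+C\log^2(2n)\lesssim\sqrt{m(G)}+n^{1/4}.$$
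Finally, $\max_g|\la gx,\xi\ra|\geq w(G,x)|\xi|$ for every $\xi$. Taking expectations gives $\gamma(Gx)\gtrsim w(G,x)\sqrt n$.
\end{proof}

\subsection{Proof of Theorem \ref{t-coh} and Corollary \ref{c-conj}}

{\it Proof of Theorem \ref{t-coh}.} We use the notation of Proposition \ref{p-coh}. The statement has four parts.
\begin{description}
\item[1] \emph{The width.} Since $c\lesssim r^2$, we may assume that $r\geq4$, and it is enough to show that $w(G,x)\lesssim1/\sqrt{\log r}$. If $\dim V_i/m_i\geq\sqrt r$ for some $i$, apply Theorem \ref{t-main} with $L=\sqrt r$ to the action on $V_i$ and to the direction of $P_{V_i}x$. Take $y$ in one of the resulting subspaces. (If $P_{V_i}x=0$, any $y\in V_i$ works.) Otherwise $s>\sqrt r$, so that $|P_{V_i}x|\leq r^{-1/4}$ for some $i$. Take $y$ in this $V_i$.

\item[2] \emph{The diameter.} If the action is reducible, then $D(G)\geq\pi/2$. If it is irreducible, Proposition \ref{p-coh} gives $c\lesssim(n/m(G))^2$, and also $c\leq n$. Proposition \ref{p-thin} and \eqref{e-D} then give $\cos D(G)\lesssim c^{-1/4}$.

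\item[3] \emph{Optimality for the width.} We adapt the example of \cite{green}. Let $G=O(q)^c\rtimes\mathrm{Sym}(c)$ act on $(\R^q)^c$. This action is irreducible, of cohomogeneity $c$. Set $h=\sum_{i\leq c}1/i$, and let the components of $x$ have norms $(ih)^{-1/2}$, for $i=1,\dots,c$. Let $y$ be a unit vector whose components have norms $y_1\geq\dots\geq y_c$, in some order. Then $y_i\leq i^{-1/2}$, and
$$\max_{g\in G}\la gx,y\ra=\sum_i\frac{y_i}{\sqrt{ih}}\geq\frac1{\sqrt h}\sum_iy_i^2\geq\frac1{\sqrt{1+\log c}}.$$

\item[4] \emph{Optimality for the diameter.} Let $\Gamma\subset O(q)$ be the group of signed permutations. Let $G=O(q)\times\Gamma$ act on real $q\times q$ matrices by left and right multiplication. This action is irreducible, with $c=q(q+1)/2$. For unit matrices $x,y$ and $h\in\Gamma$, the maximum of $\la gxh,y\ra$ over $g\in O(q)$ is the trace norm of $xhy^T$. It is thus at least $|xhy^T|$. By Schur's lemma, the average of $|xhy^T|^2$ over $h\in\Gamma$ equals $1/q$. Hence $\cos D(G)\geq q^{-1/2}\geq(2c)^{-1/4}$.\hfill$\blacksquare$
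\end{description}

\medskip

{\it Proof of Corollary \ref{c-conj}.} An irreducible action with $n\geq2$ has no nonzero fixed vector, so the average of $\la gx,y\ra$ over $G$ vanishes and $D(G)\leq\pi/2$. Conjecture \ref{conj-d} then follows from Theorem \ref{t-coh}.

Now let $G$ be finite, so that $m(G)=1$. The first part of Conjecture \ref{conj-s} is trivial for $k>n/2$. For $k\leq n/2$, apply Theorem \ref{t-main} with $L=n/k$, and take for $E$ any subspace of $V_1$ of dimension $k$. For the second part, we may assume $n\geq2$. Apply Theorem \ref{t-main} with $L=n$, and choose an orthonormal basis in each $V_i$. In the resulting basis of $\R^n$, all the coordinates of all the points of $Gx$ have absolute value at most $C/\sqrt{\log n}$.\hfill$\blacksquare$

\appendix
\section{Technical lemmas}\label{appendix}

We first record the classification results that we use. All representations are complex.

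\begin{lemma}\label{l-small}
There is a universal constant $\kappa>0$ such that the following statements hold for all sufficiently large $l$ and $q$.
\begin{enumerate}
\item A compact connected simple Lie group of rank $l$ is locally isomorphic to a special orthogonal, special unitary or symplectic group. Let $Q$ be the defining representation of the latter. Up to conjugation, a nontrivial irreducible representation of dimension at most $\kappa l^3$ is either $Q$, called {\bf standard}, or the highest weight component of $\mathrm{Sym}^2Q$, $\Lambda^2Q$ or $Q\otimes\bar Q$, called {\bf quadratic}. Quadratic representations have dimension at least $l^2/2$.
\item Consider a faithful irreducible representation, of dimension at most $\kappa q^3$, of a perfect central extension of $\Alt(q)$. Then the extension is $\Alt(q)$ itself, and the representation is labelled by $(q-1,1)$, $(q-2,2)$ or $(q-2,1,1)$. The first one, called {\bf natural}, has dimension $q-1$. The other two have dimension at least $q(q-3)/2$. Each has a nonzero vector fixed by $\Alt(q-2)$.
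\item If a nonabelian finite simple group $T$ is not alternating and has a nontrivial projective representation of dimension $u$, then $\log|T|\lesssim\log^2u$.
\end{enumerate}
\end{lemma}
The first item follows from Weyl's dimension formula; see the tables in \cite{lubeck}. The second combines the list of minimal degrees in \cite{rasala}, the exponential lower bound for the degrees of spin representations in \cite{schur}, and the branching rule. The third follows from the classification of finite simple groups and the bounds of Landazuri and Seitz \cite{ls}.

\medskip

The next lemma provides nets in simple Lie groups and in their orbits.

\begin{lemma}\label{l-net}
Let $S\subset U(d)$ be a compact connected simple Lie group. Then $S$ has a $1/d$-net for the operator norm with at most $(2d)^{C\dim S}$ points. The orbit of a unit vector $v$ has a $1/d$-net with at most $(2d)^{C\dim(Sv)}$ points.
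\end{lemma}
\begin{proof}
Every element of $S$ is conjugate to some $\exp Y$ with $Y$ in the fundamental alcove, so that $|\alpha(Y)|\leq2\pi$ for all roots $\alpha$. In an irreducible constituent of $\C^d$, any two weights are joined by a chain of at most $d$ weights, in which consecutive terms differ by a root. Moreover, $Y$ has trace zero on it. The eigenvalues of $Y$ thus have modulus at most $2\pi d$.

For the bi-invariant metric given by the Hilbert--Schmidt norm, $S$ then has diameter at most $2\pi d^{3/2}$. Let $K$ be a closed subgroup, and $\mathfrak{p}$ the orthogonal complement of its Lie algebra. Geodesics of $S/K$ through the origin are images of one-parameter subgroups tangent to $\mathfrak{p}$. Hence every coset has the form $(\exp Y)K$, with $Y$ in the ball of radius $2\pi d^{3/2}$ of $\mathfrak{p}$. This ball has a $1/d$-net with at most $(1+4\pi d^{5/2})^{\dim\mathfrak{p}}$ points, and $\exp$ is $1$-Lipschitz on skew-adjoint matrices. Take for $K$ the trivial group, or the stabilizer of $v$.
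\end{proof}

\medskip

We finish with the structure of the group acting on a block.

\medskip

{\it Proof of Proposition \ref{p-struct}.} Let $Z$ be a maximal abelian normal subgroup of $H$. It is closed. By \eqref{e-iso}, it acts on $W_\C$ through a faithful character and its conjugate, so it is cyclic or a circle. Every element of $H$ fixes or inverts $Z$. Hence the centralizer $H_1$ of $Z$ has index at most $2$.

We construct mutually commuting closed normal subgroups $N_1,N_2,\dots$ of $H$, with $Z\subsetneq N_i\subset H_1$. Suppose that $N_1,\dots,N_a$ are given, with $a\geq0$. If their common centralizer in $H_1$ is larger than $Z$, choose $N_{a+1}$ inside it, so that $\bar N_{a+1}=N_{a+1}/Z$ is a minimal nontrivial closed normal subgroup of $H/Z$. This is possible, since descending chains of closed subgroups of a compact Lie group are finite.

By maximality of $Z$, the center of each $N_i$ is $Z$. In particular, $N_i$ is not abelian. An irreducible $N_1\cdots N_a$-submodule of $W_\C$ is a tensor product of irreducible $N_i$-modules $Y_i$. By \eqref{e-iso}, $W_\C$ is a sum of copies of $Y_i$ and of its conjugate, so $Y_i$ is faithful. The dimensions $y_i=\dim Y_i$ thus satisfy $y_i\geq2$ and $\prod y_i\leq d$. The construction must then stop, and at the end we have an injection
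\begin{equation}\label{e-inj}
H_1/Z\hookrightarrow\prod_i\Aut_Z(N_i),
\end{equation}
where $\Aut_Z$ denotes the automorphisms that fix $Z$ pointwise. The map $\Aut_Z(N_i)\to\Aut(\bar N_i)$ has kernel $\mathrm{Hom}(\bar N_i,Z)$.

If $\bar N_i$ is infinite, then it is connected, by minimality. It is also semisimple with trivial center, since otherwise its center would contain a nontrivial finite characteristic subgroup. If $\bar N_i$ is finite, it is characteristically simple. There are thus two possibilities.

\emph{The group $\bar N_i$ is finite abelian.} Each $g\in N_i\setminus Z$ is conjugate to $zg$ for some $z\in Z$ with $z\neq1$. Hence $g$ has trace zero on $Y_i$. Representatives of distinct cosets of $Z$ are then orthogonal in $\mathrm{End}(Y_i)$, which gives $|\bar N_i|\leq y_i^2$.

\emph{The group $\bar N_i$ is a power $T^e$ of a nonabelian finite simple group or of a simple Lie group.} The commutator subgroups of the preimages of the $e$ factors are perfect central extensions of $T$, and together with $Z$ they generate $N_i$. Two of them have their commutators in $Z$, hence they commute, being perfect. Thus $Y_i$ is a tensor product of $e$ faithful irreducible modules of these groups, and $e\leq\log_2y_i$.

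If $T$ is a Lie group or an alternating group, we put these $e$ groups in the list $S_1,\dots,S_t$. Items 1, 2 and 3 of the proposition then hold. For such an index $i$, the group $\Aut_Z(N_i)$ embeds in $\Aut(T^e)$, in which the inner automorphisms have index at most $6^ee!$. Moreover, the image of $N/Z$ under \eqref{e-inj} contains the product of these groups of inner automorphisms.

For every other index $i$, we have $\log|\bar N_i|\lesssim\log^2y_i$, by the abelian case or by Lemma \ref{l-small}. A finite group of order $f$ has at most $f^{\log_2f}$ automorphisms, and at most $f$ homomorphisms to the circle. Hence $\log|\Aut_Z(N_i)|\lesssim\log^4y_i$.

Combining these bounds with \eqref{e-inj}, we obtain
$$\log[H:N]\lesssim1+\sum_i\log^4y_i\lesssim\log^4(2d),$$
which is item 4.\hfill$\blacksquare$

\end{document}
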